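# Ricci flows with Type I scalar curvature have bounded diameter

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a closed Ricci flow of any dimension whose scalar curvature blows up at most at the Type I rate has bounded diameter up to the singular time. Its time slices converge in the Gromov–Hausdorff sense to a compact geodesic space. This proves the Type I case of the higher-dimensional form of Perelman's bounded diameter conjecture, posed by Gianniotis.

## 1. Introduction

Let $(M^n,g(t))$, $0\le t<T_*<\infty$, be a Ricci flow on a closed connected manifold. Perelman [P, §13.2] expected the diameter to stay bounded when $n=3$. Gianniotis [G2, Conjecture 1.1] conjectured this in every dimension, "possibly under" the Type I condition $|\mathrm{Rm}|\le C/(T_*-t)$. The best previous results are the following.

- **Bounded scalar curvature.** Topping [T] bounded the diameter by $\int |R|^{(n-1)/2}$, but this integral can be unbounded on Type I flows when $n\ge4$. Iterating the distance estimate of Bamler–Zhang [BZ] on a Type I flow gives only $\operatorname{diam}\le C(T_*-t)^{-N}$.
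- **Dimension three.** The conjecture was proved by Gianniotis [G2] for Type I flows and by Fang–Li [FL2] in general. Li [L] proved Gromov–Hausdorff convergence.
- **Kähler flows.** Following Guo–Phong–Song–Sturm [GPSS] and Li–Zhang [LZ1] in the volume-noncollapsed case, Jian–Song [JS] proved a Type I scalar bound, a diameter bound and Gromov–Hausdorff convergence. Their diameter bound uses Kähler potentials.
- **General flows with Type I scalar curvature.** Li–Zhang [LZ1, Remark 5.8] obtained Gromov–Hausdorff convergence *assuming* that the final time slice is locally compact.

To my knowledge the conjecture was open for every $n\ge4$, even under a Type I bound on the full curvature tensor. We need only the scalar bound.

**Theorem A.** *Suppose $R\le A/(T_*-t)$. Then there is $C<\infty$ such that, for all $0\le s\le t<T_*$,*
$$d_{g(s)}-C\sqrt{t-s}\ \le\ d_{g(t)}\ \le\ C\big(d_{g(s)}+\sqrt{t-s}\big).\tag{1.1}$$
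*In particular, $\sup_t\operatorname{diam}(M,g(t))<\infty$. Moreover, as $t\nearrow T_*$ the distance functions converge uniformly on $M\times M$, and $(M,g(t))$ converges in the Gromov–Hausdorff sense to a compact, geodesic, doubling metric space.*

The left inequality in (1.1) is known. The right inequality and its consequences are new. Flows without a Type I scalar bound are not treated here.

**Corollary B.** *Suppose the self-similar flow of a complete gradient shrinker is a smooth pointed limit of rescalings $\lambda_i g(T_*+t/\lambda_i)$, $\lambda_i\to\infty$, of a flow as in Theorem A. Then the shrinker has a unique Gromov–Hausdorff tangent space at infinity.*

This conclusion was known for four-dimensional shrinkers with bounded scalar curvature [LZ1] and for Kähler shrinkers [LZ2].

**Method and credit.** Li–Wang [LW] use the fact that $\tau(f-n/2)$ solves the heat equation on a shrinker. The resulting *potential moment identity* lets them compare slice distance with spacetime distance at negative times of a tangent flow. We use an approximate form of this identity, at many base points at once, to make the comparison on the final slice of the original flow.

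The identity yields a dichotomy (Proposition 4.3): either paths can avoid the most singular points, or the final slice is nearly Euclidean. In the second case we adapt the nondegeneration argument of Cheeger–Jiang–Naber [CJN] and a stopping-time argument in the spirit of Semmes [S].

This requires a Hessian estimate that is *linear* in the entropy drop. Gianniotis [G1] proved such an estimate under a full Type I bound, and Fang–Li [FL2] proved a general one with a square root. Lemma 3.2 gives a linear estimate on every closed Ricci flow, weighted by a harmonic mean of heat kernels.

## 2. Preliminaries

Let $\mathcal F$ be the class of Ricci flows on closed connected $n$-manifolds that are smooth on the *closed* interval $[-2,0]$ and satisfy
$$|R|\le A/|t|\quad(t<0),\qquad \inf_{0<\tau\le4}\mu(g(-2),\tau)\ge-A.$$
We label time slices by $\tau=-t$ and write $d_\tau$ and $B_\tau$ for their distances and balls. Unless stated otherwise, $C$ depends only on $n$ and $A$. Theorem A will follow from a uniform estimate.

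**Theorem 2.1.** *Every flow in $\mathcal F$ satisfies $d_0\le C(d_\tau+\sqrt\tau)$ for $0<\tau\le\frac14$.*

### General facts

Put $\Box=\partial_t-\Delta$ and $\Box^*=-\partial_t-\Delta+R$. A function is *caloric on* $[0,T]$ if it solves $\Box v=0$ for $0\le\tau<T$ with Lipschitz data at $\tau=T$. Let $\nu_{x,\sigma;\tau}=K(x,\sigma;\cdot,\tau)\,dV$ be the conjugate heat kernel measure. We omit $\sigma$ when $\sigma=0$.

For $\nu=\nu_{x,\sigma;\tau}$ and caloric $v$, we have $v(x,\sigma)=\int v\,d\nu$. Bochner's formula gives
$$|\nabla v|(x,\sigma)\le\!\int|\nabla v|\,d\nu,\quad |\nabla v|^2(x,\sigma)\le\frac{\int v^2d\nu}{2(\tau-\sigma)},\quad \frac d{d\tau}\!\int|\nabla v|^2d\nu=2\!\int|\nabla^2v|^2d\nu.\tag{2.1}$$
In particular, the $1$-Wasserstein distance between two conjugate heat kernels is nonincreasing in $\tau$. We also use the Poincaré inequality [HN] and Wang's Harnack inequality [KS]:
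$$\operatorname{Var}_\nu\phi\le2(\tau-\sigma)\!\int|\nabla\phi|^2d\nu,\qquad \Big(\int\phi\,d\nu\Big)^2\le e^{\frac{d_\sigma(x,y)^2}{2(\tau-\sigma)}}\!\int\phi^2d\nu_{y,\sigma;\tau}.\tag{2.2}$$

Write $K_x=K(x,0;\cdot,\tau)=(4\pi\tau)^{-n/2}e^{-f_x}$ and
$$E_x=\mathrm{Ric}+\nabla^2f_x-\frac g{2\tau},\qquad w_x=\tau(2\Delta f_x-|\nabla f_x|^2+R)+f_x-n.$$
Perelman [P, §9] proved that $w_x\le0$ and $\Box^*(w_xK_x)=-2\tau|E_x|^2K_x$. The entropies
$$\mathcal W_x(\tau)=\int w_x\,d\nu_{x;\tau},\qquad \mathcal N_x(\tau)=\int f_x\,d\nu_{x;\tau}-\frac n2=\frac1\tau\int_0^\tau\mathcal W_x$$
are nonincreasing and take values in $[-A,0]$. They satisfy
$$\mathcal W_x'=-2\tau\!\int|E_x|^2d\nu_{x;\tau},\qquad 2\mathcal N_x(2\tau)-\mathcal N_x(\tau)\le\mathcal W_x(\tau)\le\mathcal N_x(\tau).\tag{2.3}$$
Direct computation gives
$$\Box(\tau f)=-w-\tfrac n2,\quad \nabla w=2\tau\big(\operatorname{div}E-E(\nabla f)\big),\quad \tau(|\nabla f|^2+R)-f=2\tau\operatorname{tr}E-w.\tag{2.4}$$

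### Consequences of the Type I bound

The following hold for flows in $\mathcal F$ and $0\le\sigma<\tau\le\frac14$. They are Lemma 3.1, Proposition 2.4 and Theorem 2.5 of [H], based on [BZ]; the last two are applied after rescaling.

- **(T1)** With $h=\tau-\sigma$ and $d=d_\tau(x,y)$, we have $C^{-1}e^{-Cd^2/h}\le h^{n/2}K(x,\sigma;y,\tau)\le Ce^{-d^2/(Ch)}$.
- **(T2)** $|B_\tau(x,r)|\le Cr^ne^{Cr/\sqrt\tau}$ for all $r$, and $|B_\tau(x,r)|\ge r^n/C$ for $r\le\sqrt\tau$.
- **(T3)** $d_\sigma\le C(d_\tau+\sqrt\tau)$ if $\sigma\ge\tau/2$.

From (T1), (T2) and Wasserstein monotonicity we get
$$\nu_{x,\sigma;\tau}\{d_\tau(x,\cdot)\ge\Lambda\sqrt{\tau-\sigma}\}\le Ce^{-\Lambda^2/C},\qquad d_\tau\le d_\sigma+C\sqrt{\tau-\sigma}.\tag{2.5}$$
By (2.1), (T1) and (T3), caloric functions satisfy the local energy bound
$$T^{-n/2}\int_\sigma^T\!\!\int_{B_T(p,\sqrt T)}|\nabla^2v|^2\,dV\,d\tau\le C_{T/\sigma}\int|\nabla v|^2d\nu_{p;T}\qquad(\sigma>0).\tag{2.6}$$
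By (T2), $B_T(x,\Lambda\sqrt T)$ is covered by $Ce^{C\Lambda}$ of the balls appearing in (2.6).

Let $W_\tau(x,y)$ be the $1$-Wasserstein distance between $\nu_{x;\tau}$ and $\nu_{y;\tau}$. By monotonicity,
$$D(x,y)=\min_{0\le r\le1/2}\big(r+W_{r^2}(x,y)\big)$$
is a metric on $M$. It is a variant of the spacetime distance of [FL1]. A ball $B(x,r)$ without subscript is a closed $D$-ball.

**Lemma 2.2.**

(a) *$D\le d_0$ and $D\le d_\tau+C\sqrt\tau$. If $D(x,y)\le\Lambda\sqrt\tau$, then $d_\tau(x,y)\le C_\Lambda\sqrt\tau$.*

(b) *For $r\le\frac12$, the ball $B(x,r)$ is covered by $C$ balls of radius $r/2$. Each of its points is joined to $x$ by a chain of at most $C$ steps of $D$-length at most $r/2$.*

(c) *For each individual flow, $\sup d_0/D<\infty$, and $d_0\le CD$ whenever $D$ is below a positive threshold depending on the flow.*

(d) $|\mathcal N_x(\tau)-\mathcal N_y(\tau)|\le CD(x,y)/\sqrt\tau$.

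*Proof.* By (2.5), $|W_\tau-d_\tau|\le C\sqrt\tau$. This gives the upper bounds on $D$. The minimizing $r$ satisfies $r\le D(x,y)$ and $d_{r^2}(x,y)\le CD(x,y)$. The rest of (a) follows from (2.5) or boundedly many applications of (T3). Part (c) follows because the flow is smooth up to $\tau=0$. For (b), use (a) and (T2) with $\tau=r^2/C'$ and $C'$ large, and subdivide a $d_\tau$-geodesic.

For (d), let $\mathcal N^*(x,\sigma)$ be the Nash entropy of $\nu_{x,\sigma;\tau}$. By [B1, Theorem 5.9],
$$|\nabla\mathcal N^*|^2\le\frac n{2(\tau-\sigma)}-\min R(\cdot,\tau),\qquad |\Box\mathcal N^*|\le\frac n{2(\tau-\sigma)}.$$
So the left side of (d) is at most $C(r+W_{r^2}(x,y))/\sqrt\tau$ whenever $r^2\le\tau/2$. If $D(x,y)^2>\tau/2$, use $|\mathcal N|\le A$. ∎

## 3. Approximate moment identities

The first lemma is a form of Bamler's almost-soliton identities [B2, §7]. Replacing the potential by a caloric function also appears in [HJ].

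**Lemma 3.1.** *Fix $x\in M$ and $\theta\in\mathbb R$. Put $U=\tau(f_x-\frac n2-\theta)$, and let $F$ be caloric on $[0,T]$ with $F=U$ at time $T$. For $0<2\sigma\le\tau\le T\le\frac14$,*
$$\int|\nabla(F-U)|^2d\nu_{x;\tau}\le T\big(\mathcal W_x(\tau)-\mathcal W_x(T)\big),$$
$$\int(F-U)\,d\nu_{x;\tau}=T(\mathcal N_x(T)-\theta)-\tau(\mathcal N_x(\tau)-\theta),$$
$$\int|w_x-\mathcal W_x(\sigma)|\,d\nu_{x;\tau}\le\mathcal W_x(\sigma)-\mathcal W_x(\tau)+C\sqrt{\sigma/\tau}.$$

*Proof.* We drop the subscript $x$. The function $v=F-U$ satisfies $\Box v=w-\theta$. By (2.4),
$$\frac d{dt}\int|\nabla v|^2d\nu=-2\int|\nabla^2v|^2d\nu-4\tau\int\langle E,\nabla^2v\rangle\,d\nu\le2\tau^2\!\int|E|^2d\nu.$$
This gives the first claim. The second holds because $\int F\,d\nu$ is constant.

For the third, put $\psi=d_\sigma(x,\cdot)$. At time $\sigma$ we have $f\ge-C$, $\sigma R\ge-A$, and
$$\sigma\int(|\nabla f|^2+R)\,d\nu=\mathcal W-\mathcal N+\tfrac n2\le\tfrac n2.$$
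Since $w\le0$, integration by parts gives
$$\int|w|\psi\,d\nu_\sigma=\int\Big(2\sigma\nabla f\cdot\nabla\psi-\big[\sigma(|\nabla f|^2+R)+f-n\big]\psi\Big)d\nu_\sigma\le C\sqrt\sigma.$$
Let $\phi$ be caloric on $[0,\tau]$ with $|\phi|\le1$, and consider $\int(w-\mathcal W(\sigma))\phi\,d\nu$. Between times $\sigma$ and $\tau$ it changes by at most $\mathcal W(\sigma)-\mathcal W(\tau)$. At time $\sigma$ we may subtract $\phi(x,\sigma)$ from $\phi$, and $|\nabla\phi|\le\tau^{-1/2}$ by (2.1). So its absolute value there is at most $C\sqrt{\sigma/\tau}$. Take the supremum over $\phi$. ∎

**Lemma 3.2.** *On any closed Ricci flow, take finitely many points $z_e$ and numbers $c_e$ with $\sum c_e=0$. Let $h$ be caloric on $[0,T]$ and equal to $\bar h=\tau\sum c_ef_{z_e}$ at time $T$. Put $G=(\sum K_{z_e}^{-1})^{-1}$. Then for $0<\sigma<T$,*
$$\int_\sigma^T\!\!\int|\nabla^2h|^2\,G\,dV\,d\tau\le T\sum c_e^2\big(\mathcal W_{z_e}(\sigma)-\mathcal W_{z_e}(T)\big).$$

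*Proof.* Abbreviate the subscript $z_e$ to $e$. Put $p_e=G/K_e$, so that $\sum p_e=1$. Put $X=\sum p_e\nabla f_e=-\nabla\log G$ and $Y_e=\nabla f_e-X$. The chain rule gives
$$\Box^*G=2G\sum p_e|Y_e|^2.$$
Let $v=h-\bar h$. Then $\nabla\Box v=\sum c_e\nabla w_e$ and $\nabla^2\bar h=\tau\sum c_eE_e$. Using (2.4) and integrating by parts,
$$\frac d{dt}\int|\nabla v|^2G\,dV=\int\Big(-2|\nabla^2v|^2-4\langle\nabla^2\bar h,\nabla^2v\rangle-\sum_e\big[2p_e|Y_e|^2|\nabla v|^2+4\tau c_eE_e(Y_e,\nabla v)\big]\Big)G\,dV.$$
The first two terms equal $-2|\nabla^2h|^2+2|\nabla^2\bar h|^2$. Put $J=\tau^2\sum c_e^2|E_e|^2/p_e$. By Cauchy–Schwarz, $|\nabla^2\bar h|^2\le J$. By completing the square, the remaining terms total at most $2J$. Since $G/p_e=K_e$,
$$\frac d{dt}\int|\nabla v|^2G\,dV+2\int|\nabla^2h|^2G\,dV\le4\tau^2\sum c_e^2\int|E_e|^2d\nu_e=-2\tau\sum c_e^2\,\mathcal W_e'.$$
Integrate, using $v=0$ at time $T$. ∎

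## 4. Blow-up limits of the final slice

A *blow-up sequence* is a sequence of flows in $\mathcal F$, parabolically rescaled about $t=0$ by factors tending to infinity, with base points $o_j$. We rescale $D$ as a length.

Fix a nonprincipal ultrafilter. Limits in $j$, the symbol $o(1)$, and "almost all $j$" refer to it. A limit statement valid for every bounded sequence of points holds uniformly on bounded sets, as one sees by choosing the worst points.

Let $(Z,D,o)$ be the ultralimit of $(M_j,D,o_j)$. It is complete. Iterating Lemma 2.2(b) shows that it is proper and path connected. By Lemma 2.2(d), $\mathcal N_z(\tau)=\lim\mathcal N_{z_j}(\tau)$ is well defined and continuous in $z\in Z$.

For sequences of functions on $M_j\times(0,T]$, write $\phi\approx\psi$ if $\phi_j-\psi_j\to0$ in $L^1(B(o_j,\Lambda)\times[\sigma,T])$ for all $\Lambda,\sigma>0$.

A sequence $v=(v_j)$ of caloric functions on $[0,T]$ is *tame* if it has the Gaussian-subcritical growth of [LW]: for every $\epsilon>0$ there is $C_\epsilon$ such that, for almost all $j$,
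$$|v_j|+|\nabla v_j|\le C_\epsilon\exp\big(\epsilon\,d_T(o_j,\cdot)^2\big).\tag{4.1}$$
By (2.1) and (2.5), it suffices to check this at time $T$. By (T1), (T2) and (2.5), functions with this growth have uniformly small tails against $\nu_{y_j,\sigma_j;\tau}$ for bounded $y_j$. For them, local $L^1$ convergence therefore implies convergence of heat kernel integrals when $\lim\sigma_j<\tau$.

For tame $v$ and points $y,z$ in a bounded set,
$$|v_j(y,0)-v_j(z,\tau)|\le C'\big(D(y,z)+\sqrt\tau\big),\tag{4.2}$$
where $C'$ depends on $v$ and the set. To see this, put $r=D(y,z)+\sqrt\tau$; we may assume $r^2\le T$. Both values are averages of $v_j(\cdot,r^2)$ against measures with Gaussian concentration at scale $r$ about $y$, so (4.1) gives (4.2). Hence $v(z)=\lim v_j(z_j,0)$ is a locally Lipschitz function on $Z$. It vanishes if $v\approx0$.

Call a tame $v$ *affine* if $|\nabla^2v|^2\approx0$.

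**Lemma 4.1.** *Let $v,v'$ be affine on $[0,T]$. Let $y_j$ be bounded and $\lim\sigma_j<\tau\le T$.*

(a) *We have $\int_\tau^T\!\int|\nabla^2v_j|^2d\nu_{y_j,\sigma_j;s}\,ds\to0$. There is a constant $\langle v,v'\rangle$ such that $\nabla v\cdot\nabla v'\approx\langle v,v'\rangle$ and $\int\nabla v_j\cdot\nabla v_j'\,d\nu_{y_j,\sigma_j;\tau}\to\langle v,v'\rangle$.*

(b) *An orthonormal family has at most $n$ members. If $\|v\|^2:=\langle v,v\rangle=0$, then $v\approx\mathrm{const}$.*

(c) *For $T'<T$ there is an affine $\tilde v\approx v$ on $[0,T']$ with $\|\tilde v-v\|=0$ and $\sup|\nabla\tilde v_j|\le\|v\|+o(1)$.*

*Proof.* The Hessian integral tends to zero on bounded sets. Its tails are uniformly small by (2.6), (4.1) and (T1). By (2.1), $\int|\nabla v_j|^2d\nu$ is therefore asymptotically independent of time. The Poincaré inequality applied to $|\nabla v_j|$ shows that $|\nabla v|^2\approx\mathrm{const}$. Polarization gives (a). Part (b) follows from (a), since tangent spaces have dimension $n$, and from the Poincaré inequality applied to $v_j$.

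By (a) and (2.1), $|\nabla v_j|(\cdot,T')\le\|v\|+o(1)$ uniformly on bounded sets. The same then holds on balls whose radii tend to infinity slowly. Extend $v_j(\cdot,T')$ from slightly smaller such balls with Lipschitz constant $\|v\|+o(1)$, and solve the heat equation. The difference from $v_j$ tends to zero in $W^{1,2}(\nu_{o_j;T'})$. Now (2.1) gives (c). ∎

**Lemma 4.2.** *Let $v$ be tame with $|v_j|\le C'(1+d_T(o_j,\cdot))^2$. Suppose that $v(z)\ge v(y)-C'D(y,z)^2$ for $z$ near some $y\in Z$. Then there are no $c,\rho_0>0$ such that $(c-|\nabla v|^2)_+\approx0$ on $B(y_j,\rho_0)\times(0,\rho_0^2)$.*

*Proof.* Suppose otherwise, and normalize $v_j(y_j,0)=0$. Constants here may depend on $v$ and $y$. For $\lambda>0$ and small $\rho>0$, put
$$m_j(\tau)=\int e^{-\lambda v_j/\rho}\,d\nu_{y_j;\tau}\qquad(0\le\tau\le\rho^2).$$
Then $m_j\ge1$ and $m_j'=\lambda^2\rho^{-2}\int|\nabla v_j|^2e^{-\lambda v_j/\rho}d\nu$.

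We have $|v_j|\le C(\rho+d+d^2)$, where $d=d_\tau(y_j,\cdot)$. By (2.5) there is $\Lambda=\Lambda(\lambda)$ such that, for all small $\rho$, the complement of $B(y_j,\Lambda\rho)$ contributes at most $\frac12$ to $m_j$. Hence $m_j'\ge\frac12c\lambda^2\rho^{-2}m_j$, up to an error tending to zero in $L^1[\rho^2/2,\rho^2]$. Therefore
$$\lim m_j(\rho^2)\ge e^{c\lambda^2/4}.$$

On the other hand, (4.2) gives $v_j(\cdot,\rho^2)\ge-C\rho-C'\Lambda^2\rho^2-o(1)$ on $B(y_j,\Lambda\rho)$, with $C$ independent of $\lambda$. For small $\rho$ this yields $\lim m_j(\rho^2)\le e^{(C+1)\lambda}+\frac12$. The two bounds contradict each other for large $\lambda$. ∎

Now assume that $\mathcal N_z(\tau)\ge\theta$ for all $z\in Z$ and $\tau>0$. Consider the closed set
$$P=\{z\in Z:\ \mathcal N_z(\tau)=\theta\text{ for all }\tau>0\}.$$
For $z\in P$, put $U_z=\tau(f_{z_j}-\frac n2-\theta)$. Let $F_z$ be the caloric function equal to $U_z$ at time $2T$, restricted to $[0,T]$. By (T1) and (2.1), it is tame with quadratic growth.

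**Proposition 4.3.**

(a) *If $P\ne Z$, then every continuous function on $Z$ that is locally constant on $Z\setminus P$ is constant.*

(b) *If $P=Z$, there are orthonormal affine functions $\hat u=(\hat u^1,\dots,\hat u^k)$, $k\le n$, such that $\hat u:Z\to\mathbb R^k$ is a $C$-bi-Lipschitz bijection, independent of $T$. Modulo functions of norm zero, they span all affine functions, and*
$$F_z-F_{z'}\equiv-\tfrac12\big(\hat u(z)-\hat u(z')\big)\cdot\hat u.\tag{4.3}$$

*Proof.* If $P=\emptyset$, then (a) holds by connectedness. So assume $P\neq\emptyset$. We may move the base point $o$ to any point of $P$.

*Step 1: the moment identity.* Let $z\in P$. By (2.3), $\mathcal W_{z_j}(\tau)\to\theta$ for every $\tau$. By Lemma 3.1 and (2.2), $F_z-U_z\to0$ in $W^{1,2}(\nu_{z_j;\tau})$, locally uniformly in $\tau>0$. Also $w_z\approx\theta$ and $|E_z|^2\approx0$. Changing $T$ therefore changes $F_z$ by an affine function that is $\approx0$ and has norm zero. For all $y\in Z$ and $\tau>0$, using (2.4), we obtain
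$$F_z(y)=\lim\int U_z\,d\nu_{y_j;\tau},\qquad |\nabla F_z|^2\approx F_z+\tfrac n2\tau-\tau^2R.\tag{4.4}$$
The last two terms are $O(\tau)$. By (T1),
$$d_\tau(z_j,\cdot)^2/C-C\tau\le U_z\le Cd_\tau(z_j,\cdot)^2+C\tau.$$
Take $\tau$ to be a small fixed multiple of $D(y,z)^2$, or let $\tau\to0$ if $y=z$. Lemma 2.2(a) then gives
$$C^{-1}D(y,z)^2\le F_z(y)\le CD(y,z)^2.\tag{4.5}$$

*Step 2: affine functions.* For $z,z'\in P$, the function $h=F_z-F_{z'}$ is affine by Lemma 3.2. Subtracting the two gradient identities (4.4) gives
$$2\nabla F_{z'}\cdot\nabla h\approx h-\|h\|^2.$$
Average this over $\{\rho^2\le\tau\le2\rho^2,\ d_\tau(z'_j,\cdot)\le\rho\}$, take the limit in $j$, and let $\rho\to0$. The left side tends to zero by (4.2), (4.4) and $F_{z'}(z')=0$. Hence
$$\|F_z-F_{z'}\|^2=h(z')=F_z(z').\tag{4.6}$$
Choose an orthonormal basis $\hat u^1,\dots,\hat u^k$ of the span of the functions $F_z-F_o$, $z\in P$, modulo norm zero. Subtract constants so that $\hat u(o)=0$. The preceding identities give
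$$2\nabla F_o\cdot\nabla\hat u^i\approx\hat u^i.\tag{4.7}$$

*Step 3: $P$ is the zero set of $F_\perp:=F_o-|\hat u|^2/4$.* Let $y\in Z$. By (4.4), the relative entropy $\int\log(K_{y_j}/K_{o_j})\,d\nu_{y_j;\tau}$ converges to
$$\mathcal H=F_o(y)/\tau+\theta-\mathcal N_y(\tau)\ \ge0.$$
For a unit vector $\xi$, let $v$ be the Lipschitz version of $\xi\cdot\hat u$ from Lemma 4.1(c). Differentiating in $\tau$ gives $\log\int e^{\lambda v_j}d\nu_{o_j;\tau}\le\lambda^2\tau+o(1)$. By Jensen's inequality, $\lambda\,\xi\cdot\hat u(y)\le\mathcal H+\lambda^2\tau$. Optimizing in $\lambda$ and $\xi$ gives $\mathcal H\ge|\hat u(y)|^2/(4\tau)$, that is,
$$F_\perp(y)\ge\tau\big(\mathcal N_y(\tau)-\theta\big)\ge0.$$
Thus $F_\perp>0$ outside $P$.

Now let $z\in P$. By (4.6), on $Z$ we can write $F_z-F_o=a\cdot\hat u+|a|^2$ with $|a|^2=F_o(z)$. Evaluating at $z$ gives $a\cdot\hat u(z)=-2|a|^2$. Since $F_\perp(z)\ge0$, also $|\hat u(z)|\le2|a|$. Hence $\hat u(z)=-2a$. This proves $F_\perp(z)=0$, and it proves (4.3) for points of $P$.

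*Step 4: proof of (a).* Suppose $\phi$ is a nonconstant function of the stated kind. Choose $o\in P$ and $y_0\notin P$ with $\phi(o)\ne\phi(y_0)$. On the open set $Y=\{y\notin P:\phi(y)=\phi(y_0)\}$, consider
$$\Psi(F_o,\hat u)=F_o^2/F_\perp\ \ge F_o.$$
By (4.5), a minimizing sequence has a limit point $y$. Since $\phi(y)=\phi(y_0)$, we have $y\ne o$. So $F_o(y)>0$, and boundedness of $\Psi$ along the sequence forces $F_\perp(y)>0$. Thus $y\in Y$ is a local minimum.

Let $(\alpha,\beta)$ be the differential of $\Psi$ at $(F_o(y),\hat u(y))$. It is nonzero because $\Psi(\lambda^2F,\lambda u)=\lambda^2\Psi(F,u)$. By Taylor's theorem, $v=\alpha F_o+\beta\cdot\hat u$ satisfies $v(z)\ge v(y)-C'D(y,z)^2$ near $y$. By (4.4) and (4.7),
$$|\nabla v|^2\approx\alpha^2F_\perp+|\beta+\alpha\hat u/2|^2+O(\tau).$$
By (4.2), the right side has a positive lower bound near $(y_j,0)$. This contradicts Lemma 4.2.

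*Step 5: proof of (b).* By (4.3) and (4.6), $|\hat u(z)-\hat u(z')|^2=4F_z(z')$. So $\hat u$ is bi-Lipschitz by (4.5).

Given $\xi\in\mathbb R^k$, minimize $|\hat u-\xi|^2$ on $Z$, say at $y$. Lemma 4.2 applied to $(\hat u(y)-\xi)\cdot\hat u$ forces $\hat u(y)=\xi$. So $\hat u$ is onto.

Finally, suppose an affine $v$ of norm one is orthogonal to $\hat u$. By Lemma 4.1(c) we may take it uniformly Lipschitz, so it has at most linear growth on $Z\cong\mathbb R^k$. Then $v+|\hat u|^2$ attains a minimum at some $y$. The function $v+2\hat u(y)\cdot\hat u$ has nonzero norm, which contradicts Lemma 4.2. ∎

## 5. Necks

Call $(x,r)$ a *$\delta$-neck with value $\theta$* if $r\le\delta\le\frac14$ in the unrescaled flow and
$$|\mathcal N_z(\tau)-\theta|\le\delta\quad\text{for all } z\in B(x,r/\delta),\ \tau\in[\delta r^2,r^2/\delta].$$
A *neck sequence* is a blow-up sequence with $P=Z$. Rescaling $\delta_j$-necks to unit size, with $\delta_j\to0$, produces one.

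**Lemma 5.1.** *There is $\gamma=4^{-b}$, with $b=b(n,A)\in\mathbb N$, with the following property. Take a neck sequence, bounded points $y_j$, numbers $0\le\sigma<\tau$ and an integer $l\ge1$. Put $T=\gamma^{-l}\tau$. Let $v_j$ be any caloric functions on $[0,T]$ with $\int\nabla v_j\cdot\nabla\hat u_j\,d\nu_{y_j,\sigma;\tau}=0$. Put $I(s)=\int|\nabla v_j|^2d\nu_{y_j,\sigma;s}$. Then for almost all $j$,*
$$I(\tau)\le(1-\gamma/2)^l\,I(T),\qquad I(T)\le\frac2\gamma\big(I(T)-I(\gamma T)\big).$$

*Proof.* Regard $I(s)$ as a quadratic form on caloric functions.

*Claim.* For some $b$, every neck sequence has the following property for all bounded $y_j$ and $0\le\sigma<s$. For almost all $j$, there is no $(k+1)$-dimensional space on which $I(s/\gamma)$ is positive definite and $I(s)\ge(1-\gamma)I(s/\gamma)$.

Otherwise, take a counterexample for each $b$ and rescale it so that $s=2^{-b}$ and $s/\gamma=2^b$. Select one term for which such a space exists, $(y_j,1)$ is a $1/b$-neck, and $\hat u_j(\cdot,0)$ is $C$-bi-Lipschitz on $B(y_j,b)$ up to an additive error $1/b$. The selected terms, with base points $y$, form a neck sequence indexed by $b$. We may assume $k$ is constant. The new limit space embeds bi-Lipschitzly in $\mathbb R^k$. By Proposition 4.3(b), the new sequence has at most $k$ orthonormal affine functions.

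In each selected space choose an $I(2^b)$-orthonormal basis, with mean values zero. We show that each basis element $v$ is tame on every fixed interval $[0,T']$. The function $q(p)=\int|\nabla v|^2d\nu_{p,T';2^b}$ has $\nu_{y,\sigma;T'}$-average $1$. By (T1) and (T2), $q(p')\le C$ at some $p'\in B_{T'}(y,\sqrt{T'})$. Then (2.1) and (2.2) give
$$|\nabla v|^2(p,T')\le C\exp\frac{d_{T'}(p,p')^2}{2(2^b-T')}.$$
Together with the mean value normalization, this gives (4.1). Since $I(2^{-b})\ge(1-4^{-b})I(2^b)$, (2.1) shows that these $k+1$ functions are affine and orthonormal. This contradiction proves the claim.

Now take $s=\gamma^{-i}\tau$ with $0\le i<l$. We show that $I(s)\le(1-\gamma/2)I(s/\gamma)$ for $v_j$, which gives both assertions. We may normalize $I(s/\gamma)=1$. The cross terms between $v_j$ and $\hat u_j$ vanish at time $\tau$. They remain $o(1)$ up to time $s/\gamma$, by (2.1), Cauchy–Schwarz and Lemma 4.1(a). So $I(s)>1-\gamma/2$ would contradict the claim on the span of $\hat u_j$ and $v_j$. ∎

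Fix $C_0\ge1$ such that $D(z,z')\le\frac12C_0|\hat u(z)-\hat u(z')|$ in Proposition 4.3(b), and put $C_1=10nC_0$. For a caloric map $u$ into $\mathbb R^k$, write $u(z)=u(z,0)$ and define
$$\Gamma(z,r)=\Big(\int\nabla u^i\cdot\nabla u^m\,d\nu_{z;r^2}\Big)_{i,m},\qquad \mathcal E(z;\sigma,\tau)=\int_\sigma^\tau\!\!\int|\nabla^2u|^2d\nu_{z;s}\,ds,$$
$$H(x,r)=r^{-n}\int_{r^2}^{4r^2}\!\!\int_{B(x,C_1r)}|\nabla^2u|^2\,dV\,d\tau.$$

**Lemma 5.2.** *For $\epsilon>0$ and $l\in\mathbb N$ there is $\delta\in(0,\epsilon)$ with the following property. Let $(x,r)$ be a $\delta$-neck. Let $u$ be a caloric map on $[0,r^2/\delta]$ into $\mathbb R^k$, $1\le k\le n$, with $|\nabla u^i|\le2$ and $\Gamma(x,r)\ge\frac12\mathrm{Id}$. Assume*
$$D(x,z)\le C_0|u(x)-u(z)|+r\quad\text{for } z\in B(x,3r).\tag{5.1}$$
*Then:*

(i) *$\mathcal E(z;\epsilon r^2,r^2/\epsilon)\le\epsilon$ for $z\in B(x,r/\epsilon)$.*

(ii) *$D(z,z')\le C_0|u(z)-u(z')|+\epsilon r$ on $B(x,r/\epsilon)$.*

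(iii) *Every $\xi$ with $|\xi-u(x)|\le nr$ lies within $\epsilon r$ of $u(B(x,2nC_0r))$.*

(iv) *Suppose points $z_e\in B(x,C_1r)$, indexed by $e\in\{\pm1\}^k$, satisfy $e_i(u^i(z_e)-u^i(x))\ge r/8$ for all $i$. Then, with $T=4\gamma^{-l}$ and $C$ independent of $l$,*
$$H(x,r)\le C(1-\gamma/2)^l\,\mathcal E(x;\gamma Tr^2,Tr^2)+C_l\sum_e\big(\mathcal W_{z_e}(r^2)-\mathcal W_{z_e}(2Tr^2)\big).$$

*Proof.* Take any sequence satisfying the hypotheses with $\delta_j\to0$, normalized so that $r=1$ and $u(x)=0$. It suffices to prove the conclusions for almost all $j$.

Fix $\tau$. Subtract from $u^i$ its orthogonal projection onto $\hat u$ for the form $I(\tau)$ based at $(x,0)$. The remainder satisfies $\lim I(T')\le C$ for every $T'$, since $|\nabla u^i|\le2$. Lemma 5.1, with arbitrarily large exponent, gives $I(\tau)\to0$. Hence $u$ is affine on every interval, which proves (i).

On $Z$ we therefore have $u=\mathsf M\hat u+\mathrm{const}$ for a matrix $\mathsf M$ with $|\mathsf M|\le C$ and $\mathsf M\mathsf M^T\ge\frac12\mathrm{Id}$. If $\mathsf M$ had a kernel, some $z$ would satisfy $u(z)=u(x)$ and $D(x,z)=2$, contrary to (5.1). So $\mathsf M$ is invertible, with $\|\mathsf M^{-1}\|\le\sqrt2$. This proves (ii) and (iii).

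For (iv), the convex hull of the points $u(z_e)$ contains the ball of radius $1/8$ about $u(x)$. By (4.3) there are coefficients with $|c_e^m|\le C$ and $\sum_ec_e^m=0$ such that
$$h^m=\sum_ec^m_eF_{z_e}\quad\text{satisfies}\quad\|h^m-\hat u^m\|=0.$$
Let $Y=B_{1/2}(x,1)$, the unit ball in the slice $\tau=\frac12$. For $y\in Y$, write $\nu^y=\nu_{y,1/2;\tau}$. Choose $a=a(y)$, $|a|\le C$, so that $v=u^i-a\cdot h$ is orthogonal to $\hat u$ for the form $I(4)$ based at $(y,\frac12)$. By (2.1) and Lemma 5.1,
$$2\int_1^4\!\!\int|\nabla^2v|^2d\nu^y d\tau\le I(4)\le\frac4\gamma(1-\gamma/2)^l\int_{\gamma T}^T\!\int|\nabla^2v|^2d\nu^y d\tau.$$
For almost all $j$ this holds for all $y\in Y$, since otherwise we could choose a violating sequence $y_j$. Therefore
$$\int_1^4\!\!\int|\nabla^2u|^2d\nu^y d\tau\le C(1-\gamma/2)^l\int_{\gamma T}^T\!\int|\nabla^2u|^2d\nu^y d\tau+C\int_1^T\!\!\int|\nabla^2h|^2d\nu^y d\tau.$$

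Integrate over $y\in Y$. This replaces $\nu^y$ by the conjugate heat flow whose density $\varrho$ equals $1_Y$ at time $\frac12$. By (T1), $\varrho\ge1/C$ on $B(x,C_1)\times[1,4]$. For each $z\in B(x,C_1)$ we have $\varrho\le CK_z$ at time $\frac12$, and hence for all $\tau\ge\frac12$ by comparison. Thus $\varrho\le CK_x$ and $\varrho\le CG$, with $G$ as in Lemma 3.2. That lemma, with initial time $2T$, bounds the last term and gives (iv). ∎

## 6. Proof of Theorem 2.1

Call $\theta\in\mathbb R$ *good* if there is $C_\theta$ such that, for every flow in $\mathcal F$, every $x$ and every $r\le\frac12$,
$$\mathcal N_x(r^2)\ge\theta\quad\Longrightarrow\quad d_0\le C_\theta D\ \text{ on } B(x,r/C_\theta).$$
Positive numbers are vacuously good. Any number larger than a good number is good.

If $-A$ is good, then $d_0\le CD$ whenever $D\le1/C$. For small $\tau$, subdivide a $d_\tau$-geodesic into pieces of length at most $\sqrt\tau$ and use Lemma 2.2(a). This proves the theorem for small $\tau$, and (T3) covers the remaining $\tau$.

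So suppose $-A$ is not good. Let $\theta_*\in[-A,0]$ be the infimum of the good numbers. We derive a contradiction.

### Step 1. An extremal pair

Since $\theta_*-1/j$ is not good, there are flows and $(x_j,r_j)$ with $\mathcal N_{x_j}(r_j^2)\ge\theta_*-1/j$ such that some pair in $B(x_j,r_j/j^2)$ has $d_0>j^2D$. Put
$$L_j=\sup\Big\{\frac{d_0(y,z)}{D(y,z)}:\ y\ne z,\ \ D(x_j,y)+\sqrt j\,D(y,z)\le r_j/j\Big\}.$$
For large $j$ we have $j^2\le L_j<\infty$, by Lemma 2.2(c). Choose a pair $(y_j,z_j)$ in this set with ratio at least $L_j/2$. Rescale so that $D(y_j,z_j)=1$, and take $y_j$ as base point.

On every bounded set of this blow-up sequence, the definition of $L_j$ and Lemma 2.2(d) give, for large $j$,
$$d_0(p,q)\le L_jD(p,q)\ \text{ if } D(p,q)\le\tfrac12,\qquad \mathcal N_p(\tau)\ge\theta_*-C/j\ \text{ if }\tau\le j^3.\tag{6.1}$$

### Step 2. Only necks matter

Apply Section 4 with $\theta=\theta_*$. By (6.1) and Lemma 2.2(b), the function
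$$\phi(p)=\lim d_0(y_j,p_j)/L_j$$
is finite and continuous on $Z$. If $p\notin P$, then $\mathcal N_p(\tau)$ exceeds a good number for some $\tau$. Since $L_j\to\infty$, $\phi$ is constant near $p$. But $\phi(y)=0$ and $\phi(z)\ge\frac12$. By Proposition 4.3, $P=Z$ and $k\ge1$.

Fix $s=s(n,A)\ge1$ with $|\hat u(z)-\hat u(y)|\le s/4$. The same argument shows that, for each fixed $\delta$,
$$d_0(x,x')\le o(1)\,L_j\,r\qquad\big(x'\in B(x,2C_1r)\big),\tag{6.2}$$
uniformly over all $x\in B(y_j,C_1s)$ and $r\le s$ for which $(x,r)$ is *not* a $\delta$-neck with value $\theta_*$. Indeed, rescale any sequence of such pairs $(x,r)$ to unit size. By (6.1), its limit has $\mathcal N\ge\theta_*$, and failure of the neck condition gives $P\ne Z$. The analogue of $\phi$ is then identically zero by Proposition 4.3(a).

### Step 3. A tree of cubes

The integer $l$ and the small number $\epsilon\ll1/C_1$ will be chosen depending only on $n,A$. Take $\delta$ from Lemma 5.2. Let $u=u_j$ be the Lipschitz version of $\hat u$ on $[0,s^2/\delta]$ from Lemma 4.1(c). All statements below hold for almost all $j$.

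By Lemma 2.2(c), choose $\rho_j\to0$ so that $d_0\le CD$ whenever $D\le2C_1\rho_j$.

Let $Q_0\subset\mathbb R^k$ be the cube of side $s$ centered at $u(y_j)$. We build a finite tree of closed dyadic subcubes $Q$, with centers $c_Q$ and sides $r_Q$. Each carries a point $x_Q$ such that
$$|u(x_Q)-c_Q|\le2\epsilon r_Q\quad\text{and (5.1) holds at }(x_Q,r_Q).$$
Start with $x_{Q_0}=y_j$. Classify each cube $Q$ of the tree as follows.

- It is a *good leaf* if $r_Q\le\rho_j$, or if $(x_Q,r_Q)$ is not a $\delta$-neck with value $\theta_*$.
- Otherwise it is a *bad leaf* if $\Gamma(x_Q,r_Q)\not\ge\frac12\mathrm{Id}$.
- Otherwise it is *interior*.

Lemma 5.2 applies at each interior cube. We add its $2^k$ children to the tree and choose their points by (iii). They satisfy (5.1) by (ii). The leaves tile $Q_0$.

For cubes of the tree,
$$D(x_Q,x_{Q'})\le C_1r_Q\quad\text{if } Q'\subset Q,\text{ or if } Q' \text{ has side } r_Q \text{ and touches } Q.\tag{6.3}$$
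The first case is a geometric series, by (iii). For the second, induct on the generation. The parents coincide or touch, so both points lie within $4C_1r_Q$ of the point of one parent. Part (ii) at that parent bounds their distance by $C_0(\sqrt k+4\epsilon)r_Q+2\epsilon r_Q\le C_1r_Q$.

In particular, every $x_Q$ lies in $B(y_j,C_1s)$. Since $P=Z$ and $u$ is orthonormal, any fixed generation contains no leaf for almost all $j$. So the largest side of a leaf is $o(1)$.

### Step 4. Bad leaves have small total volume

For interior $Q$, put
$$H(Q)=H(x_Q,r_Q),\qquad \mathcal E(Q)=\sup_{z\in B(x_Q,C_1r_Q)}\mathcal E(z;r_Q^2,4r_Q^2).$$
By (i) and (T1), $\mathcal E(Q)\le\epsilon$ and $H(Q)\le C\epsilon$. Let $\Sigma_{\mathcal E}=\sum|Q|\,\mathcal E(Q)$ and $\Sigma_H=\sum|Q|\,H(Q)$, summed over interior cubes. We prove
$$\Sigma_{\mathcal E}\le C\Sigma_H+C\sqrt\epsilon,\tag{6.4}$$
$$\Sigma_H\le C(1-\gamma/2)^l\,\Sigma_{\mathcal E}+C_l\,\epsilon.\tag{6.5}$$

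*Proof of (6.4).* Fix an interior $Q$, and write $r=r_Q$ and $d=d_{4r^2}$. Extend the grid of side $r$ to $\mathbb R^k$. Let $m=m(Q)\ge0$ be the largest integer such that all grid cubes within $m$ steps of $Q$ in each coordinate are interior.

Since $u$ is Lipschitz at time $4r^2$, (2.5) gives
$$|u(p)-c_Q|\le C_2\big(d(x_Q,p)+r\big)$$
with $C_2=C_2(n,A)$. Call $p$ *near* if the right side is at most $mr$. Every grid cube $Q'$ containing the image of a near point is interior.

We claim that a near point $p$ with $u(p)\in Q'$ lies in $B(x_{Q'},C_1r)$. Move from $x_Q$ to $p$ in small steps along a minimizing $d$-geodesic, all of whose points are near. Successive cubes coincide or touch. If the claim holds at one step, then (6.3) bounds the relevant distance at the next step by $(2C_1+1)r$. Part (ii) improves this to $C_1r$. This proves the claim.

For $z\in B(x_Q,C_1r)$ and $\tau\in[r^2,4r^2]$, (T1) and (2.5) give
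$$K_z(p,\tau)\le Cr^{-n}e^{-d(x_Q,p)^2/(Cr^2)}.$$
The points that are not near contribute at most $Ce^{-m^2/C}$ to $\mathcal E(z;r^2,4r^2)$, by (2.6). They also contribute at most $\epsilon$. Taking the geometric mean of these two bounds, and using the claim for near points, we get
$$\mathcal E(Q)\le C\sum_{Q'\text{ interior},\ r_{Q'}=r}e^{-|c_{Q'}-c_Q|/r}H(Q')+C\sqrt\epsilon\,e^{-m(Q)}.$$

It remains to show that $\sum|Q|e^{-m(Q)}\le C$. Some grid cube $m+1$ steps from $Q$ is not interior. It lies outside $Q_0$, or inside a leaf of side at least $r$, and no leaf contains $Q$. So $Q$ lies within $C(m+1)r$ of $\partial S$, where $S$ is $Q_0$ or a leaf with $r_S\ge r$. For fixed $S,r,m$, such cubes have total volume at most $C(m+1)^k\,r\,r_S^{k-1}$. Multiply by $e^{-m}$ and sum over $m$, over dyadic $r\le r_S$, and over $S$. The result is at most $C|Q_0|$. This proves (6.4).

*Proof of (6.5).* For almost every $\xi\in Q_0$, let $S(\xi)$ be the leaf containing $\xi$, and put $z(\xi)=x_{S(\xi)}$. With $T=4\gamma^{-l}$, define for interior $Q$
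$$\omega(Q)=\frac1{|Q|}\int_Q\big(\mathcal W_{z(\xi)}(r_Q^2)-\mathcal W_{z(\xi)}(2Tr_Q^2)\big)\,d\xi.$$
For fixed $\xi$, the intervals $[r_Q^2,2Tr_Q^2]$ of the interior cubes containing $\xi$ overlap at most $C_l$ times. They lie in $[4r_{S(\xi)}^2,2Ts^2]$. The parent of $S(\xi)$ is a $\delta$-neck, so (2.3) gives $\mathcal W_{z(\xi)}(4r_{S(\xi)}^2)\le\theta_*+\delta$. Since $P=Z$, we also have $\mathcal W_{z(\xi)}(2Ts^2)\ge\theta_*-\delta$. Hence
$$\sum_Q|Q|\,\omega(Q)\le C_l\,\delta.$$

In the corner subcube of $Q$ of side $r_Q/4$ indexed by $e\in\{\pm1\}^k$, choose $\xi_e$ at which the integrand is at most $4^k\omega(Q)$. The leaf $S(\xi_e)$ is either a child of $Q$ or lies in that corner subcube. In both cases $e_i(c_{S(\xi_e)}-c_Q)_i\ge r_Q/4$. So (iv) applies to the points $z_e=z(\xi_e)$.

Suppose $Q$ has at least $bl$ ancestors, and let $Q^{(i)}$ be the ancestor of side $2^ir_Q$. Recalling that $\gamma=4^{-b}$ and using (6.3), we obtain
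$$H(Q)\le C(1-\gamma/2)^l\sum_{i=b(l-1)+1}^{bl}\mathcal E(Q^{(i)})+C_l\,\omega(Q).$$
Multiply by $|Q|$ and sum. The cubes with a given $i$-th ancestor have total volume at most that of the ancestor. The first $bl$ generations contribute at most $C_l\epsilon$. This proves (6.5).

Now fix $l$ so large that the first term of (6.5) can be absorbed in (6.4). The sums are finite, so $\Sigma_{\mathcal E}\le C\sqrt\epsilon$.

Let $S$ be a bad leaf. By Lemma 4.1(a), $\Gamma(x_S,2s)\ge\frac34\mathrm{Id}$. The matrix $\Gamma(x_S,2s)-\Gamma(x_S,r_S)$ is nonnegative by (2.1), and it has an eigenvalue at least $\frac14$. Taking its trace, and using (i) at the parent of $S$ together with (6.3),
$$\tfrac14\le2\,\mathcal E(x_S;r_S^2,4s^2)\le2\epsilon+2\sum_{Q\supsetneq S}\mathcal E(Q).$$
Multiplying by $|S|$ and summing gives
$$\sum_{S\text{ bad}}|S|\le10\,\Sigma_{\mathcal E}\le C\sqrt\epsilon.\tag{6.6}$$

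### Step 5. A short path

Fix a small $\kappa>0$. For $\zeta\in[0,\kappa]^k$, join $u(y_j)+\zeta$ to $u(z_j)+\zeta$ inside $Q_0$ by changing one coordinate at a time.

For uniformly random $\zeta$, each of the $k$ segments meets a given leaf $S$ with probability at most $(r_S/\kappa)^{k-1}$. For almost every $\zeta$, the leaves met by one segment have sides summing to at most $s$. By (6.6), we can choose $\zeta$ so that the successive leaves $S_1,\dots,S_N$ along the path satisfy
$$\sum_ir_{S_i}\le ks,\qquad \sum_{S_i\text{ bad}}r_{S_i}\le C\kappa^{1-k}\sqrt\epsilon.$$

Consider two consecutive leaves $S,S'$, named so that $r_S\ge r_{S'}$. The tree cube of side $r_S$ containing $S'$ touches $S$. So $D(x_S,x_{S'})\le2C_1r_S$ by (6.3). There are two cases.

- If $S$ is good, then $d_0(x_S,x_{S'})\le o(1)L_jr_S$, by (6.2) or by the choice of $\rho_j$.
- If $S$ is bad, then $d_0(x_S,x_{S'})\le2C_1L_jr_S$, by (6.1), since leaves have side $o(1)$.

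Finally, $\hat u$ is bi-Lipschitz on $Z$. So $D(y_j,x_{S_1})$ and $D(z_j,x_{S_N})$ are at most $C\kappa+o(1)$, and (6.1) applies to these two pairs. Adding all the distances gives
$$\tfrac12L_j\le d_0(y_j,z_j)\le L_j\big(C\kappa+C\kappa^{1-k}\sqrt\epsilon+o(1)\big),$$
where $C$ is independent of $\kappa$ and $\epsilon$. Choosing first $\kappa$ and then $\epsilon$ small gives a contradiction. Hence $-A$ is good, and Theorem 2.1 follows. ∎

## 7. Proofs of Theorem A and Corollary B

*Proof of Theorem A.* For $t\in[T_*/2,T_*)$, translate and rescale the flow on $[0,t]$ to $[-2,0]$. For $t'<t$ we have
$$\min R(\cdot,0)\le R(\cdot,t')\le A/(t-t'),$$
and $\inf_{0<\tau\le2T_*}\mu(g(0),\tau)>-\infty$. So all these flows belong to one class $\mathcal F$, after increasing $A$.

Theorem 2.1 and (2.5) give (1.1) when $t\ge T_*/2$ and $t-s\le T_*/16$. Taking $s=t-T_*/16$ bounds the diameter. The remaining cases of (1.1) follow from this bound and from smoothness on $[0,T_*/2]$.

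The left inequality in (1.1) shows that $d_{g(t)}$ converges pointwise to a pseudometric $d_*$. The right inequality gives $d_{g(t)}\le C(d_{g(s)}+\sqrt{T_*-s})$ for all $t\ge s$. Using finite nets for $g(s)$ with $s$ close to $T_*$, we see that the convergence is uniform.

Thus $d_*$ is continuous, and the quotient $M/\{d_*=0\}$ is a compact Gromov–Hausdorff limit of $(M,g(t))$. It is geodesic because it is a compact limit of length spaces. It is doubling by Lemma 2.2(b) and the uniform small-scale comparison $D\le d_0\le CD$ proved in Section 6. ∎

*Proof of Corollary B.* Let $(N,h(t))$, $t<0$, be the self-similar flow, and let $p$ be a minimum point of the potential. Estimate (1.1) is scale invariant, so it passes to $h(t)$. As above, $d_{h(t)}$ converges locally uniformly as $t\nearrow0$.

Since $d_{h(t)}\ge d_{h(-1)}-C$ for $t\geq -1$, the $h(t)$-balls of a fixed radius about $p$ stay in a fixed compact set. Hence $(N,h(t),p)$ converges in the pointed Gromov–Hausdorff sense. This pointed space is isometric to $(N,|t|\,h(-1),p)$, which proves the corollary. ∎
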